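# Topological recursion for quadratic differentials is resurgent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let φ be a quadratic differential with simple zeros and no simple poles on a compact Riemann surface. We prove that the free energy of topological recursion on its spectral curve is resurgent, with Borel singularities only at periods. If φ has a pole, the free energy is Borel summable in every direction without saddle connections. We compute the Stokes automorphism in every direction, proving the formula conjectured by Iwaki and Mariño for these curves. For Fuchsian differentials on the sphere, the Fourier series of the Borel sums converges to the isomonodromic tau function in Fock–Goncharov coordinates.

## 1. Introduction

### 1.1 The problem and previous results

Bertola, Korotkin and Del Monte [BKM] computed three terms of the WKB expansion of the generating function of the monodromy map for 2×2 Fuchsian systems. This was a first step towards the expansion of the isomonodromic tau function in shear (Fock–Goncharov) coordinates.

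The expected full answer is a Fourier transform of the partition function $\exp\sum\hbar^{2g-2}F_g$ of topological recursion [EO, EM]. Formal versions are due to Iwaki [I] for Painlevé I, and to Eynard–Garcia-Failde [EG] and Marchal–Orantin [MO] for hyperelliptic curves. The series diverges, and three statements about it have been conjectured [I, GM, IM]:

1. Its Borel transform continues endlessly, with singularities at periods of the spectral curve.
2. It is Borel summable when there is no saddle connection, and the Fourier series of the Borel sums converges to a tau function.
3. Its Stokes automorphisms are given by a dilogarithm formula whose constants are BPS indices.

The best general result is the factorial upper bound of Borot–Eynard–Giacchetto [BEG], which gives convergence of the Borel transform near the origin. Summability is known for special spectral curves of genus zero: the hypergeometric curves (Iwaki–Kidwai [IK]) and the degenerate Painlevé curves (Alameddine–Laub–Marchal [ALM]; see also [AMNO]). To my knowledge the three statements were open in positive genus, even for Painlevé I. Recent work such as [IT] takes summability and Fourier convergence as assumptions.

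We prove the three statements for spectral curves of quadratic differentials, with base curve and spectral curve of any genus. The identification with a tau function is proved in the Fuchsian setting of [BKM]. Covers of higher degree and toric mirror curves are not treated.

### 1.2 Setting

Let φ be a meromorphic quadratic differential on a compact connected Riemann surface $C$. Assume that **φ has at least one zero, all zeros are simple, and there are no simple poles.**

Let Σ be the spectral double cover, σ its involution, and λ = √φ. Near each zero $a_j$ of λ choose a coordinate ζ with
$$w:=\int_{\sigma p}^{p}\lambda=\tfrac43\zeta^3 .$$
Let $N$ be the genus of Σ. Fix a symplectic basis $A,B$ of $H_1(\Sigma,\mathbb Z)$. It determines normalized holomorphic differentials $du$, a period matrix Π and a Bergman kernel $\omega_{0,2}$. Topological recursion is
$$\omega_{g,n+1}(p_0,I)=\sum_j\operatorname*{Res}_{p=a_j}\frac{\int_{\sigma p}^p\omega_{0,2}(p_0,\cdot)}{4\lambda(p)}\Big[\omega_{g-1,n+2}(p,\sigma p,I)+\sum{}'\,\omega_{g_1,|I_1|+1}(p,I_1)\,\omega_{g_2,|I_2|+1}(\sigma p,I_2)\Big].$$
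The primed sum is over $g_1+g_2=g$ and $I_1\sqcup I_2=I$, omitting $\omega_{0,1}$. For $g\ge2$ put $F_g=\omega_{g,0}=\frac1{2-2g}\sum_j\operatorname{Res}_{a_j}\frac w2\,\omega_{g,1}$.

For $\chi=(\alpha,\beta)\in\mathbb C^{2N}$ define
$$\hat F(\alpha)=\sum_{2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\oint_{\alpha\cdot B}\!\!\cdots\oint_{\alpha\cdot B}\omega_{g,n},\qquad \hat Z=e^{\hat F},\qquad \hat T(\chi)=\sum_{\mathbf n\in\mathbb Z^N}c_{\mathbf n}\hat Z(\mathbf n+\alpha),$$
where $c_{\mathbf n}=\exp\big(i\pi(\mathbf n+\alpha)\cdot\Pi(\mathbf n+\alpha)+2\pi i(\mathbf n+\alpha)\cdot\beta\big)$.

Thus $\hat F(0)=\sum_{g\ge2}\hbar^{2g-2}F_g$. The series $\hat T$ is the non-perturbative partition function of [EM] without its prefactor. Its constant term is the theta constant $\Theta=\Theta[\chi](0)$.

For $f=\sum f_k\hbar^k$ write
$$\check f(\xi)=\sum_k \frac{f_k\,\xi^k}{k!},\qquad \mathcal S^L_\theta f=\frac1\hbar\int_0^{Le^{i\theta}}e^{-\xi/\hbar}\check f(\xi)\,d\xi,\qquad \mathcal S_\theta=\mathcal S_\theta^\infty .$$

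Lengths are measured in the flat metric $|2\lambda|$, which is complete off the poles. A saddle connection $e$ of direction θ has two lifts $e',e''$, oriented so that $\arg\lambda=\theta$. Put $\gamma_e=e'+e''$ and $Z_e=\oint_{\gamma_e}\lambda$, so that $|Z_e|$ is the length of $e$. There are finitely many saddle connections of bounded length. Hence the sets
$$\mathcal P_\ell=\{Z_{e_1}+\dots+Z_{e_k}:\ k\ge1,\ |Z_{e_1}|+\dots+|Z_{e_k}|\le\ell\},$$
formed from saddle connections of all directions, are finite.

### 1.3 Results

**Theorem 1 (resurgence and summability).** *Let $f$ be $\hat T(\chi)$, $\hat Z(\alpha)$ or $\hat F(\alpha)$.*

*(a) The series $\check f$ converges and extends holomorphically to the complement of the half-lines $Z_e[1,\infty)$. It continues analytically along every path $\xi(\ell)$ from $0$, parametrized by arc length, such that $\xi(\ell)\notin\mathcal P_\ell$ for all ℓ.*

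*(b) If φ has a pole and no saddle connection has direction θ, then $f$ is Borel summable in direction θ. The sums $\mathcal S_\theta\hat T$ and $\mathcal S_\theta\hat Z$ are holomorphic for $\operatorname{Re}(e^{i\theta}/\hbar)>0$ and entire in χ. The series $\sum_{\mathbf n}c_{\mathbf n}\mathcal S_\theta\hat Z(\mathbf n+\alpha)$ converges to $\mathcal S_\theta\hat T$.*

Now fix any direction θ. For a cycle γ of class $\gamma^A\cdot A+\gamma^B\cdot B$ and period $Z_\gamma$, set
$$Y_\gamma=(-1)^{\gamma^A\cdot\gamma^B}\exp\big(2\pi i(\gamma^B\cdot\beta-\gamma^A\cdot\alpha)-Z_\gamma/\hbar\big).$$
For a saddle connection $e$ of direction θ, let $X_e=-Y_{\gamma_e}$ if its endpoints differ and $X_e=Y_{\gamma_e}$ if they coincide.

A *left turn* at a zero is the continuation that leaves flat angle π on the left. For a lift $e'$, let $\dots\to e_2'\to e_1'\to e'$ be the maximal chain of lifts joined by left turns. It may be periodic. Put
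$$U_{e'}=1+X_{e_1}+X_{e_1}X_{e_2}+\cdots,\qquad Q_e=1+X_eU_{e'}U_{e''},\qquad \Lambda_e=\log Q_e, \tag{1.1}$$
$$\chi'=(\alpha',\beta')=\chi+\frac1{2\pi i}\sum_e\Lambda_e\,(\gamma_e^B,\gamma_e^A), \tag{1.2}$$
$$G=-\frac1{2\pi i}\sum_e\int_{1/\hbar}^{\infty}\big(xZ_e-2\pi i\,\gamma_e^B\cdot\beta'\big)\,\partial_x\Lambda_e\,dx .\tag{1.3}$$
In (1.3) the integrand is evaluated at $\hbar=1/x$, along the ray $\arg x=-\theta$.

**Theorem 2 (Stokes automorphism).** *For every θ, every $L>0$ and all small $\epsilon>0$,*
$$\mathcal S^L_{\theta+\epsilon}\hat T(\chi)=e^{G}\,\mathcal S^L_{\theta-\epsilon}\hat T(\chi')+O(e^{-L/(2|\hbar|)})$$
*as $\hbar\to0$ with $\arg\hbar=\theta$, locally uniformly in χ. If φ has a pole and the saddle connections of direction θ form a forest, the identity holds with $L=\infty$ and no error term.*

Truncation is needed in general because saddle directions can accumulate at θ. Formula (7.1) gives the exact statement in the Borel plane.

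Suppose that $\gamma_e=k_e\gamma$ for one cycle γ and positive integers $k_e$. The BPS indices of [GMN] are defined by $\prod_e Q_e^{k_e}=\prod_k(1-Y_\gamma^k)^{k\Omega(k\gamma)}$. With $\Lambda=\sum k_e\Lambda_e$, integrating (1.3) gives
$$2\pi i\,G=-\sum_k\Omega(k\gamma)\operatorname{Li}_2(Y_\gamma^k)+\Big(\frac{Z_\gamma}\hbar-2\pi i\,\gamma^B\cdot\beta\Big)\Lambda-\frac{\gamma^A\cdot\gamma^B}2\Lambda^2 .$$
By (1.1), a single non-closed saddle connection has Ω = 1. A single closed one has Ω = −1, and a cylinder bounded by two disjoint closed ones has Ω = −2.

For example, take $N=1$, $\gamma=B$ and Ω = 1. Put $2\pi i\rho=2\pi i\beta-Z_\gamma/\hbar$ and $\tau_\pm=e^{-2\pi i\alpha\rho}\mathcal S_{\theta\pm\epsilon}\hat T$. Theorem 2 then reads
$$\tau_-(\alpha,\rho)=e^{\operatorname{Li}_2(e^{2\pi i\rho})/(2\pi i)}\;\tau_+\Big(\alpha-\tfrac1{2\pi i}\log(1-e^{2\pi i\rho}),\,\rho\Big).$$
This is the formula conjectured in [IM].

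Finally, let $\varphi=\sum_k\big(\frac{r_k^2}{(z-z_k)^2}+\frac{h_k}{z-z_k}\big)dz^2$ on $\mathbb P^1$, with $r_k\ne0$ fixed and with ∞ neither a zero nor a pole. Use the $z_k$ and $\nu=\frac1{2\pi i}\oint_A\lambda$ as local coordinates. Let $F_0,F_1$ be the usual free energies of genus 0 and 1; see (8.1).

**Theorem 3 (tau function).** *Suppose that no saddle connection has direction θ. For small ħ with $\arg\hbar=\theta$ and any $\rho\in\mathbb C^N$, put*
$$\tau=e^{F_0/\hbar^2+F_1}\,(\mathcal S_\theta\hat T)\Big(0,\ \rho+\frac1{2\pi i\hbar}\oint_B\lambda\Big).$$
*Then τ is the Jimbo–Miwa–Ueno tau function of a 2×2 Fuchsian system with exponents $\pm r_k/\hbar$, defined where $\tau\neq0$. The monodromy of this system is the nonabelianization, along the Stokes graph, of the rank one local system with holonomies $e^{2\pi i\nu/\hbar}$ along $A$ and $e^{-2\pi i\rho}$ along $B$.*

Up to sign, these holonomies are monomials in the Fock–Goncharov coordinates [GMN, HoN]. By Theorem 1(b), τ is the convergent sum $\sum_{\mathbf n} e^{2\pi i\mathbf n\cdot\rho}\mathcal Z_{\mathbf n}$, where $\mathcal Z_{\mathbf n}$ is the Borel sum of $\exp\sum_{g\ge0}\hbar^{2g-2}F_g(\nu+\hbar\mathbf n)$. This is the exact, all-order form of the expansion sought in [BKM].

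### 1.4 Method and credit

We write $\hat T$ as a Fredholm determinant that glues the Szegő kernel of Σ to one Airy kernel at each zero. This gives a convergent formula for the Borel transform.

Hao and Neitzke [HN] proposed a regularized Szegő determinant on a spectral network as a tau function. They anticipated a link with Borel summation and suggested Airy models as in the Deift–Zhou method. Our formal identity is close to the KP integrability theorem of [ABDKS]. The weights (1.1) come from the wall-crossing rules of [GMN]. We compare determinants using the Malgrange form, as in [Be, BK]. Dilogarithmic transition functions for tau functions appear in [BK, CLT].

## 2. The Airy measure

Let $\hbar>0$ and $w=\frac43\zeta^3$. Let $\Gamma_0=\{w>0\}$ consist of three rays oriented outwards. With $b_\nu(z)=\sqrt{2z/\pi}\,e^zK_\nu(z)$, where $K_\nu$ is the modified Bessel function, put
$$\psi_1(\zeta)=b_{1/3}(-w/2\hbar),\qquad\psi_2(\zeta)=\zeta\, b_{2/3}(-w/2\hbar).$$
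In each sector of $\mathbb C\setminus\Gamma_0$ we have $\zeta^{-1/2}e^{w/2\hbar}(\psi_1,\psi_2)=(y(\zeta^2),\hbar y'(\zeta^2))$, where $y$ solves $\hbar^2y''(X)=Xy(X)$.

The $\psi_i$ are $O(|\zeta|^{1/2})$ at $0$. At infinity, $\psi_1$ and $\psi_2/\zeta$ are $1+O(\zeta^{-3})$. The connection formula for $K_\nu$ shows that both satisfy
$$f_+(\zeta)-f_-(\zeta)=-i\,e^{-w/\hbar}f(-\zeta)\quad\text{on }\Gamma_0, \tag{2.1}$$
where $+$ denotes the left side. Their Wronskian is $\psi_2(\zeta)\psi_1(-\zeta)-\psi_1(\zeta)\psi_2(-\zeta)=2\zeta$. Define
$$K(\zeta,\eta)=\frac{\psi_2(\zeta)\psi_1(-\eta)-\psi_1(\zeta)\psi_2(-\eta)}{\zeta^2-\eta^2},\qquad dm(s)=e^{-w(s)/\hbar}\frac{ds}{2\pi}.$$
The kernel $K$ has residue 1 at ζ = η and no pole at ζ = −η. Plemelj's formula in either variable gives
$$K(\zeta,\eta)-\frac1{\zeta-\eta}=\int_{\Gamma_0}\frac{K(-s,\eta)}{\zeta-s}\,dm(s)=\int_{\Gamma_0}\frac{K(\zeta,t)}{-t-\eta}\,dm(t). \tag{2.2}$$
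The rays may be deformed within the sectors $|\arg w|<\pi/4$. There $|K(-s,t)|\le C/(|s|+|t|)$.

Define a measure on $\Gamma_0^2$ by
$$\mu_\hbar(ds,dt)=dm(s)\,\delta_s(dt)+K(-s,t)\,dm(s)\,dm(t).$$
Combining the two equations in (2.2) shows that their left side equals $\int(\zeta-s)^{-1}(-t-\eta)^{-1}\mu_\hbar(ds,dt)$. Let $\hat K$ be the asymptotic expansion of that left side; it is a series in positive integer powers of ħ. For polynomials $h$ it follows that
$$\operatorname*{Res}_{\zeta=0}\operatorname*{Res}_{\eta=0}\hat K(\zeta,\eta)\,h(\eta,\zeta)=-\int h(-t,s)\,\mu_\hbar(ds,dt). \tag{2.3}$$

**Lemma 4.** *There is a complex measure $\mathfrak m$ on $\Gamma_0^2\times[0,\infty)$, independent of ħ, with the following properties.*

- *$\mu_\hbar(ds,dt)=\int_v e^{-v/\hbar}\,\mathfrak m(ds,dt,dv)$.*
- *It is supported in $v\ge\max(w(s),w(t))$.*
- *It is homogeneous of degree one under $(s,t,v)\mapsto(\varepsilon s,\varepsilon t,\varepsilon^3v)$, $\varepsilon>0$.*
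- *$|\mathfrak m|\{v\le V\}=CV^{1/3}$ with $C<\infty$.*

*Proof.* We use the classical representation
$$b_\nu(w/2\hbar)=1+\int_0^\infty e^{-v/\hbar}\,h_\nu(v/w)\,\frac{dv}w,\qquad h_\nu(v)=\frac d{dv}\,{}_2F_1(\tfrac12-\nu,\tfrac12+\nu;1;-v).$$
Both $h_\nu$ and $vh_\nu'$ are $O((1+v)^{\nu-3/2})$.

Give the Laplace transform of a measure $\mathfrak n$ on $[0,\infty)$ the submultiplicative norm $\int e^{-v}|\mathfrak n|(dv)$. For $s\in\Gamma_0$, the function $\psi_1(-s)$ and its $s\partial_s$-derivative have norm $O(1)$. For $\psi_2(-s)$ the corresponding bound is $O(|s|^{1/2}+|s|)$.

With $r=|s|+|t|$ this gives $\|K(-s,t)\|\le C(r^{-3/2}+r^{-1})$. Indeed, if $s,t$ lie on one ray with ratio in $[\frac12,2]$, apply the mean value theorem to the numerator. Otherwise $|s^2-t^2|\ge cr^2$.

This bound is integrable against $e^{-w(s)-w(t)}|ds||dt|$. So $\mathfrak m$ exists and $\int e^{-v}|\mathfrak m|<\infty$. The factors $e^{-w/\hbar}$ give the support condition. The scaling of $\mu_\hbar$ and uniqueness of Laplace transforms give homogeneity, which implies the last property. ∎

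## 3. A formal Fredholm series

Let $E$ be the prime form. The Szegő kernel is
$$S(p,q)=\frac{\Theta[\chi](\int_q^pdu)}{\Theta\;E(p,q)} .$$
In $p$ it is a section of a bundle $\mathcal L_\chi$ of half-differentials. This bundle has multipliers $e^{2\pi i\alpha}$ along $A$ and $e^{-2\pi i\beta}$ along $B$, relative to the spin structure of characteristic zero.

Take a small disc around each zero, with a flat frame times $\sqrt{d\zeta}$. Let $S_0(p,q)=1/(\zeta(p)-\zeta(q))$ if $p,q$ lie in the same disc, and $S_0=0$ otherwise. Then $H=S-S_0$ is holomorphic. We also allow one further coordinate disc, away from the zeros. Consider
$$\Theta\,\sum_{n\ge0}\frac{(-1)^n}{n!}\int\det\big[H(-t_i,s_k)\big]_{i,k=1}^n\prod_{i=1}^n\mu_\hbar(ds_i,dt_i). \tag{3.1}$$
Each pair $(s_i,t_i)$ is attached to one zero, and the integral includes the sum over zeros.

**Proposition 5.** *If the integrands are replaced by their Taylor series, (3.1) equals $\hat T(\chi)$. If the determinants are bordered by a row and column with $-t_0=s_0=p$ in the extra disc, the result is $\sum_{\mathbf n} c_{\mathbf n}\hat Z(\mathbf n+\alpha)\hat W_{\mathbf n+\alpha}(p)$, where*
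$$\hat W_\alpha(p)=2\pi i\,\alpha\cdot du(p)+\sum_{2g-1+n>0}\frac{\hbar^{2g-1+n}}{n!}\oint_{\alpha\cdot B}\!\!\cdots\oint_{\alpha\cdot B}\omega_{g,n+1}(p,\cdot).$$

*Proof.* Let $\omega^{\rm Ai}_{g,n}$ be the differentials of the Airy curve $\lambda=2\zeta^2d\zeta$. For a germ $f$ at $0$ put
$$\tau_{\rm Ai}[f]=\exp\sum_{n\ge1,\ 2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\operatorname{Res}\cdots\operatorname{Res}\ \omega^{\rm Ai}_{g,n}\,f(\zeta_1)\cdots f(\zeta_n).$$
We use three known results.

**(A) The graph formula** [E, DOSS]. For $n\ge1$ and $2g-2+n>0$, $\omega_{g,n}(p_1,\dots,p_n)$ is a sum over connected stable graphs of genus $g$ with $n$ leaves, weighted by $1/|\mathrm{Aut}|$. A vertex is labelled by a zero and carries $\omega^{\rm Ai}_{g_v,n_v}$. An edge carries a double primitive of $\omega_{0,2}-S_0^2$. The $i$-th leaf carries a primitive of $\omega_{0,2}(p_i,\cdot)$. One takes residues in all vertex variables.

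**(B) The Kontsevich–Witten tau function.** The function $\tau_{\rm Ai}$ is a KP tau function whose two-point function is the expansion of $K$ [Ko, BE, BY]. The determinant formula for KP tau functions [SW, BY] therefore gives
$$\tau_{\rm Ai}[f]=\sum_n\frac1{n!}\operatorname{Res}\prod_i\hat K(\zeta_i,\eta_i)\,\det[H_f(\eta_i,\zeta_k)],\qquad H_f(\eta,\zeta)=\frac{e^{f(\eta)-f(\zeta)}-1}{\eta-\zeta}.$$

**(C) Fay's identity** [F]:
$$\Theta\det[S(p_i,q_k)]=\Theta[\chi]\Big(\sum_i\int_{q_i}^{p_i}du\Big)\,\frac{\prod_{i<k}E(p_i,p_k)E(q_k,q_i)}{\prod_{i,k}E(p_i,q_k)} .$$

Formula (A) also holds for $F_g$, $g\ge2$. To see this, pair the leaf of $\omega_{g,1}$ with $w/2$. The dilaton equation removes the leaf and multiplies its vertex by $2-2g_v-n_v$, where $n_v$ is the remaining valence. Vertices that become unstable or isolated contribute zero. The factors add up to $2-2g$.

Let $f$ be the formal centred Gaussian field on the discs, modulo locally constant functions, with covariance $d_pd_q\,\mathbb E[f(p)f(q)]=\omega_{0,2}-S_0^2$. Put $f_\alpha=f+2\pi i\alpha\cdot\int du$. Wick's theorem and (A) give
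$$\hat Z(\alpha)=\mathbb E\prod_j\tau_{\rm Ai}[f_\alpha|_{a_j}],\qquad \hat Z(\alpha)\hat W_\alpha(p)=\mathbb E\Big[df_\alpha(p)\prod_j\tau_{\rm Ai}[f_\alpha|_{a_j}]\Big]. \tag{3.2}$$

Call points $(p_i;q_k)$ *balanced* if each disc contains equally many $p$'s and $q$'s. For balanced points, (C), Cauchy's determinant and $\omega_{0,2}=d_pd_q\log E$ give
$$\Theta\det[S(p_i,q_k)]=\sum_{\mathbf n}c_{\mathbf n}\,\mathbb E\det\big[e^{f_{\mathbf n+\alpha}(p_i)}S_0(p_i,q_k)e^{-f_{\mathbf n+\alpha}(q_k)}\big].$$
Expand $\det(S-S_0)$ in complementary minors. A minor of $S_0$ vanishes unless it is balanced, so only balanced minors of $S$ occur. Hence
$$\Theta\det H=\sum_{\mathbf n} c_{\mathbf n}\,\mathbb E\det H_{f_{\mathbf n+\alpha}},$$
where the last matrix is block diagonal over the discs. Insert this in (3.1) and apply (2.3), (B) and (3.2). In the bordered case the extra block is $df_{\mathbf n+\alpha}(p)$. ∎

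By (C), $\Theta\det H$ is entire in χ. Consequently, **bounds that are locally uniform off $\{\Theta=0\}$ extend across that divisor by the maximum principle.** We use this without further comment.

## 4. The Borel transform and summability

We claim that, with $\varepsilon^3=\xi$,
$$\check T(\xi)=\Theta\sum_{n\ge0}\frac{(-\varepsilon)^n}{n!}\int_{v_1+\dots+v_n\le1}\det\big[H(-\varepsilon t_i,\varepsilon s_k)\big]\prod_i\mathfrak m(ds_i,dt_i,dv_i). \tag{4.1}$$
If $|H|\le C$, Hadamard's inequality bounds the determinant by $C^nn^{n/2}$. So the series converges for small ε.

For a monomial of degree $d$ in the $s_i,t_i$, homogeneity shows that its integral over $\sum v_i\le\xi$ is $c\,\xi^{(d+n)/3}$. Its integral against $\prod\mu_\hbar$ is therefore $c\,\Gamma(1+\frac{d+n}3)\hbar^{(d+n)/3}$. By (2.3), $c=0$ unless $3\mid d+n$. Now (4.1) follows from Proposition 5.

Continue ζ and the frames along the geodesic rays from each zero. We write $s$ for a point of such a ray and $-s$ for its image under σ. In (4.1), the points $\varepsilon s$ lie on outgoing segments of direction $\arg\xi$ and length at most $|\xi|$. The points $-\varepsilon t$ lie on the corresponding incoming segments.

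If one of these segments meets a zero, or an outgoing one meets an incoming one, there is a saddle connection of direction $\arg\xi$ and length at most $2|\xi|$. Otherwise $H$ is holomorphic near the compact set of integration. Thus
$$\check T\text{ is holomorphic on }\ \mathbb C\setminus\textstyle\bigcup_eZ_e[\tfrac12,\infty),\ \text{ and entire in }\chi. \tag{4.2}$$

*Proof of Theorem 1(b).* When φ has a pole, the absence of saddle connections is an open condition on $(\varphi,\theta)$. Under this condition every ray from a zero tends to a pole, locally uniformly in $(\varphi,\theta)$ [St; BS, §§3, 5].

Let $z$ be a coordinate at a pole of λ. If the pole is simple, outgoing and incoming rays cannot both end there. If it has order $k+1\ge2$, then $w\sim cz^{-k}$, and the two kinds of rays approach it in disjoint closed sectors. In both cases $\int du$ and $dz/d\zeta$ stay bounded.

Hence $H(-t,s)$ is polynomially bounded along the rays, uniformly for directions near θ. Insert $1\le e^{\delta|\xi|(1-\sum v_i)}$ in (4.1). For some $M$ and every $\delta>0$ we obtain
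$$|\check T(\xi)|\le Ce^{\delta|\xi|}\sum_n\frac{C^nn^{n/2}}{n!}\Big(\int e^{-\delta v}(1+v)^M|\mathfrak m|\Big)^n=C_\delta\, e^{\delta|\xi|}.$$
This proves the claim for $\hat T$.

The function $e^{-2\pi i\alpha\cdot\beta}\check T$ is entire and periodic in β. Its Fourier terms are $e^{-2\pi i\alpha\cdot\beta}c_{\mathbf n}\check Z(\mathbf n+\alpha)$. This gives the claims for $\hat Z$ and for the Fourier series. Finally, the logarithm of a Borel summable series with constant term 1 is Borel summable. ∎

By Fubini's theorem, $\mathcal S_\theta\hat T$ is the series (3.1) taken along the full rays.

## 5. Lateral sums and a Riemann–Hilbert problem

Rotating λ and ħ together, assume θ = 0. Put $x=1/\hbar\gg0$ and fix $L$.

### 5.1 Contours

Let $\mathcal G\subset\Sigma$ be the graph formed by the lifted horizontal saddle connections and the initial segments of length $L$ of all other horizontal rays at the zeros. Orient it by λ > 0.

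At each zero, the six edges are alternately outgoing and incoming. The six corners are alternately *left* (to the left of both edges) and *right*. The involution σ exchanges left and right.

From each zero and each outgoing edge, follow $\mathcal G$ by left turns. The path is periodic or stops at a free end of $\mathcal G$. Push it slightly to the left of the saddle edges and of the zeros it passes, keeping its endpoints fixed. A periodic path uses the same closed curve on every later circuit. Call this system of paths $\Gamma_+$, and define $\Gamma_-$ in the same way with right in place of left.

For $\Gamma=\Gamma_\pm$, the sets Γ and σΓ meet only at the zeros. In the ζ-plane of its initial zero, each path lies close to a ray of $\Gamma_0$. Extend each finite path to infinity along $\Gamma_0$, and set $S(-t,s)=0$ when $s$ or $t$ lies on an extension. Keep $S_0(-t,s)=-1/(t+s)$ for paths with the same initial zero.

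Then $|H(-t,s)|\le Ce^{c(|w(s)|+|w(t)|)}$, where the growth comes from holonomy along periodic paths. So (3.1), taken along Γ, converges for large $x$. Call its sum $T_\Gamma=\Theta D$, and write $T_\pm=T_{\Gamma_\pm}$. We have $D\to1$ as $x\to\infty$.

**Lemma 6.** *For small $\epsilon>0$, $T_\pm=\mathcal S^L_{\pm\epsilon}\hat T+O(e^{-Lx/2})$, locally uniformly in χ.*

*Proof.* Choose ϵ so that no saddle connection of length at most $2L$ has direction in $[-\epsilon,\epsilon]\setminus\{0\}$. Integrate (4.1) and use Lemma 4. Up to $O(e^{-Lx/2})$, this identifies $\mathcal S^L_\epsilon\hat T$ with (3.1) restricted to the straight segments of direction ϵ and length $L$.

For small ϵ these segments lie in thin left neighbourhoods of the paths. Those neighbourhoods are disjoint from their σ-images, so $H$ is holomorphic there. By Cauchy's theorem, each path of $\Gamma_+$ can be deformed into such a segment followed by a curve on which $\operatorname{Re}w\ge L\cos\epsilon$.

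The part of $|\mu_\hbar|$ involving the latter curves has mass $O(e^{-Lx/2})$, even with the growth factor included. Hadamard's inequality gives the same error for the series. The proof for $\Gamma_-$ is identical. ∎

### 5.2 The resolvent

This subsection also applies when Γ consists of the full rays in Theorem 1(b).

Put $\varrho=dm/|ds|$. On $L^2$ of the disjoint union of the paths, let $\mathbf S$ have kernel $\varrho(t)^{1/2}S(-t,s)\varrho(s)^{1/2}$. Define $\mathbf S_0$ and $\mathbf K$ similarly, with one block for each zero.

These operators are bounded by Hilbert's inequality, and (2.2) says that $(1-\mathbf S_0)^{-1}=1+\mathbf K$. The difference $\mathbf S-\mathbf S_0$ is trace class, because $H$ is piecewise analytic and the weight decays exponentially. Hence
$$D=\det\big((1-\mathbf S)(1-\mathbf S_0)^{-1}\big).$$
If $\Theta\ne0$ and $D\ne0$, the resolvent of $\mathbf S$ defines a kernel $R$ satisfying
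$$R(p,q)-S(p,q)=\int_\Gamma S(p,s)R(-s,q)\,dm(s)=\int_\Gamma R(p,t)S(-t,q)\,dm(t). \tag{5.1}$$
Across each path, $f=R(\cdot,q)$ has the jump
$$f_+(p)-f_-(p)=\kappa(p)f(\sigma p). \tag{5.2}$$
Here the *weight* $\kappa(p)$ is the map between fibres of $\mathcal L_\chi$ that equals $-ie^{-xw}$ in the frames continued along the path and its σ-image.

Let $W$ and $W_0$ be the constant terms of $R$ and $S$ on the diagonal. They are one-forms. By Fredholm's formula for the resolvent, $T_\Gamma W$ is the bordered version of (3.1).

**Lemma 7.** *(i) Near a zero, $R(\cdot,q)=y_1(\zeta^2)\psi_1+y_2(\zeta^2)\psi_2$ with $y_i$ holomorphic, where the cuts of the $\psi_i$ are moved to Γ. The forms $W(p)$ and $R(\sigma p,p)$ are bounded there.*

*(ii) $R(\cdot,q)$ is the only section holomorphic off $\Gamma\cup\{q\}$ that has the jumps (5.2), has the pole of $S(\cdot,q)$, is bounded near the zeros, and is at most logarithmic at the ends of Γ.*

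*Proof.* (i) Solve for $y_1,y_2$ from $f(\pm\zeta)$, using the Wronskian $2\zeta$. The results are even in ζ and have no jumps, by (2.1) and (5.2). They are $O(|\zeta|^{-1/2})(|f(\zeta)|+|f(-\zeta)|)$.

Up to a holomorphic function, $f$ is the Cauchy transform of a finite measure. So it is locally in $L^{3/2}$ for area measure, and the $y_i$ are integrable. An even, integrable, holomorphic function on a punctured disc has a removable singularity.

Apply the same argument to $R-K$ in each variable. By Hartogs' theorem, $R-K=\sum y_{ik}(\zeta^2,\eta^2)\psi_i(\zeta)\psi_k(-\eta)$ with $y_{ik}$ holomorphic, so $R-K$ is bounded. The expression of the $\psi_i$ through Airy functions shows that $K(-\zeta,\zeta)$ and the constant term of $K$ on the diagonal are $O(\zeta)$.

(ii) For any such $f$, the section $f-S(\cdot,q)-\int S(\cdot,s)f(-s)\,dm$ is holomorphic on Σ. It vanishes because $\Theta\ne0$. Now use the invertibility of $1-\mathbf S$. ∎

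Let $z^1,z^2$ be the points above $z\in C$. In flat frames times $\sqrt{dz}$, write
$$\big(R(z^i,z'^k)\big)=\frac{I}{z-z'}+J^0(z)+O(z-z'),\qquad J=J^0dz+x\operatorname{diag}\big(\lambda(z^1),\lambda(z^2)\big).$$
Suppose the column $(f(z^1),f(z^2))^t$ is multiplied by $M$ across a curve. By (5.1), the matrix kernel becomes $M(z)R\,M(z')^{-1}$. Also, $M$ becomes constant after conjugation by $\operatorname{diag}(e^{x\int\lambda})$. Therefore
$$J\mapsto MJM^{-1}. \tag{5.3}$$

### 5.3 Variation of the determinant

Let $\Lambda_e(x)$ be small differentiable functions, put $Q_e=e^{\Lambda_e}$, and define χ′ by (1.2). Comparing multipliers, we identify sections of $\mathcal L_{\chi'}$ with sections of $\mathcal L_\chi$ that jump by $f_+=Q_ef_-$ across each $\gamma_e$. We express $S$ and κ for χ′ in this fixed bundle, so that $\partial_x$ makes sense.

**Lemma 8.** *There is a function $c(x)$, depending only on $x$ and the number of zeros, such that*
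$$2\pi i\,\frac d{dx}\log T_\Gamma(\chi')=\int_\Gamma\partial_x\kappa(p)\,R(\sigma p,p)+\sum_e\partial_x\Lambda_e\Big(\oint_{\gamma_e}W+2\pi i\,\gamma_e^B\cdot\beta'\Big)+c(x).$$

*Proof.* First move the $\gamma_e$ slightly off the zeros, so that they cross $\Gamma\cup\sigma\Gamma$ transversally. We have
$$\frac d{dx}\log D=-\operatorname{tr}\big((1-\mathbf S)^{-1}\partial_x\mathbf S\big)+\operatorname{tr}\big((1-\mathbf S_0)^{-1}\partial_x\mathbf S_0\big).$$
The operator $\partial_x\mathbf S$ is the sum of $\phi_1\mathbf S+\mathbf S\phi_2$ and the operator built from $\partial_xS$. The multiplication operators $\phi_i$ come from the weights and frames, and $\phi_1+\phi_2=\partial_x\log\kappa$. They are $O(\zeta^3)$ at the zeros, which makes $\phi_1\mathbf S$ and $\mathbf S\phi_2$ trace class. The same holds for $\partial_x\mathbf S_0$.

Since $dm=-\kappa\,ds/(2\pi i)$, the $\phi_i$ contribute the integral over Γ. The trace involving $\mathbf S_0$ equals $-\sum_j\int wK(-s,s)\,dm$. By Cauchy's theorem it does not depend on the paths, and it gives $c(x)$.

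Next,
$$\partial_xS(p,q)=-\frac1{2\pi i}\sum_e\partial_x\Lambda_e\oint_{y\in\gamma_e}S(p,y)S(y,q),$$
because both sides have the same jumps and no poles. This is an integral of rank one operators with norms $O(\operatorname{dist}(y,\Gamma\cup\sigma\Gamma)^{-1/2})$, so it converges in trace norm. By (5.1) it contributes $\sum\partial_x\Lambda_e\oint_{\gamma_e}(W-W_0)$.

The theta series gives $\partial_\beta\log\Theta=\oint_AW_0$ and $\partial_\alpha\log\Theta=\oint_BW_0+2\pi i\beta$. Adding the derivative of $\log\Theta$ at χ′ proves the formula for the displaced curves. By Lemma 7(i) the integrands are bounded near the zeros, so we may let the displacement tend to zero. ∎

## 6. Proof of Theorem 2

By Lemma 6 it suffices to prove the exact identity
$$T_+(\chi)=e^G\,T_-(\chi'). \tag{6.1}$$
By analyticity we may assume $\Theta\ne0$.

Moving a path across a region replaces a solution $f$ of (5.2) by $f\pm\kappa\cdot f\circ\sigma$ in that region. We can therefore collapse both systems $\Gamma_\pm$ onto $\mathcal G$, adding the weights along each edge. By Cauchy's theorem and Lemma 7(i), the integrals in Lemma 8 can be collapsed too.

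**Step 1: the weights of $\Gamma_+$.** Let κ now denote the total weight of $\Gamma_+$. At a zero, label the outgoing edges counterclockwise by $k\in\mathbb Z/3$. Give each incoming edge the label of its σ-image.

In the frame of that zero, write $\kappa=-iU_ke^{-xw}$ on outgoing edges and $\kappa=-iV_ke^{-xw}$ on incoming ones. On non-saddle edges $V_k=0$. Each outgoing edge carries one new path and the paths turning left into it, so
$$U_{k+1}=1+V_k. \tag{6.2}$$

Along a lift of $e$ we claim that $V(\text{end})=X_e\,U(\text{start})$. The curve $\gamma_e$ passes straight through its zeros, and at each passage ζ can be chosen real and increasing along it. The ratio $V/U$ is therefore $e^{-xZ_e}$ divided by the multiplier of $\mathcal L_\chi$ along $\gamma_e$ in the tangent framing. By Johnson's description of spin structures [J], that multiplier is
$$-(-1)^{\gamma_e^A\cdot\gamma_e^B+d}\,e^{2\pi i(\gamma_e^A\cdot\alpha-\gamma_e^B\cdot\beta)},$$
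where $d$ is the number of self-crossings. Here $d=1$ if $e$ is closed and $d=0$ otherwise. This proves the claim.

So the $U$'s are those of (1.1). On $\gamma_e$ we have $1-\kappa(p)\kappa(\sigma p)=1+U_kV_k=Q_e$. Put $Q=1$ on non-saddle edges.

**Step 2: the weights of $\Gamma_-$.** We claim that the total weights of $\Gamma_-$ for χ′, expressed in $\mathcal L_\chi$, are $\kappa/Q$.

These weights are transported correctly along edges, so it remains to check the right-turn rule at a zero. Write $Q_k=1+U_kV_k$. A holomorphic frame of $\mathcal L_{\chi'}$ is obtained by multiplying $f$ by
$$1,\quad Q_2,\quad Q_2/Q_1,\quad Q_0Q_2/Q_1,\quad Q_0/Q_1,\quad Q_0$$
in the six corners, counterclockwise from outgoing edge 0. In this frame $\kappa/Q$ has coefficients
$$\tilde U_k=U_k\,Q_{k+1}/Q_{k+2},\qquad \tilde V_k=V_k\,Q_{k+2}/Q_{k+1}.$$
The right-turn rule $\tilde U_0=1+\tilde V_1$ reads $U_0Q_1=Q_2+V_1Q_0$. By (6.2), both sides equal $U_0(1+V_1+V_0V_1)$. The other two rules follow by symmetry.

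For large $x$ the transport and turning rules have a unique solution, because the transport factors are small. This proves the claim.

**Step 3: the two problems agree.** Let $p$ lie on an edge, and put $\kappa_1=\kappa(p)$ and $\kappa_2=\kappa(\sigma p)$. Cross the edge from right to left. The successive jumps of $(f(p),f(\sigma p))^t$ for $(\Gamma_+,\chi)$ and for $(\Gamma_-,\chi')$ are the factors on the two sides of
$$\begin{pmatrix}1&\kappa_1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\kappa_2&1\end{pmatrix}=\begin{pmatrix}1&0\\-\kappa_2/Q&1\end{pmatrix}\begin{pmatrix}Q&0\\0&1/Q\end{pmatrix}\begin{pmatrix}1&\kappa_1/Q\\0&1\end{pmatrix}. \tag{6.3}$$
This identity holds because $Q=1-\kappa_1\kappa_2$. By Lemma 7(ii), the two collapsed problems have the same kernel $R$. Hence they have the same $J$ off $\mathcal G$.

**Step 4: comparison of determinants.** In Lemma 8 write $\oint_{\gamma_e}W=\oint_{\gamma_e}(W+x\lambda)-xZ_e$. Along the projection of an edge, the integrands then add up to
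$$\sum_i\operatorname{tr}\big(J_i\,M_i^{-1}\partial_xM_i\big).$$
Here the $M_i$ are the factors on the relevant side of (6.3), and $J_i$ is the value of $J$ just before the $i$-th jump.

By (5.3) and the Leibniz rule, this sum equals $\operatorname{tr}(JM^{-1}\partial_xM)$, where $M$ is the total jump and $J$ is taken on the right of the edge. By Step 3 it is the same for both systems. Subtracting the two instances of Lemma 8 leaves
$$2\pi i\,\frac d{dx}\log\frac{T_+(\chi)}{T_-(\chi')}=\sum_e\big(xZ_e-2\pi i\,\gamma_e^B\cdot\beta'\big)\partial_x\Lambda_e .$$
The ratio tends to 1 as $x\to\infty$. Integration gives (6.1).

**The forest case.** A forest has no periodic left- or right-turn path, and it does not separate $C$. The closure of a recurrent trajectory is a domain bounded by saddle connections, and it avoids the poles [St]. So if φ has a pole, there are no recurrent trajectories, and every non-saddle ray from a zero tends to a pole.

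We can now take $L=\infty$. Rays of direction ±ϵ follow the paths of $\Gamma_\pm$ into the poles, so these directions have no saddle connections. The polynomial bound of §4 holds on the thin sectors between the rays and the paths. The deformation in Lemma 6 then gives $T_\pm=\mathcal S_{\pm\epsilon}\hat T$ exactly.

The weights vanish to high order at the poles, so the Cauchy integrals stay bounded there. The rest of the proof is unchanged. ∎

## 7. Proof of Theorem 1(a)

Keep θ = 0. Let ω range over the semigroup generated by the horizontal periods $Z_e$, including $0$. Expanding in exponentials, write
$$e^Gf(\chi')=\sum_\omega e^{-\omega x}\,\mathcal D_\omega(x)f(\chi).$$
Each $\mathcal D_\omega(x)$ is a differential operator in χ whose coefficients are entire in χ and polynomial in $x$. Also $\mathcal D_0=1$. By Theorem 2 and Taylor's formula,
$$P(x):=\int_0^{Le^{i\epsilon}}e^{-x\xi}\,\check T\,d\xi-\sum_{\omega<L}e^{-\omega x}\mathcal D_\omega(x)\int_0^{Le^{-i\epsilon}}e^{-x\xi}\,\check T\,d\xi=O(e^{-Lx/3}).$$
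So $\tilde P(\eta)=\int_0^\infty e^{x\eta}P(x)\,dx$ is holomorphic for $\operatorname{Re}\eta<L/3$. For $\operatorname{Re}\eta<0$ it equals
$$I(\eta)=I_+(\eta)-\sum_{\omega<L}\mathcal D_\omega(\partial_\eta)I_-(\eta-\omega),\qquad I_\pm(\eta)=\int_0^{Le^{\pm i\epsilon}}\frac{\check T(\xi)\,d\xi}{\xi-\eta}.$$

Take $\eta_0\in(0,L/3)$ outside the semigroup. The expression $I$ is holomorphic near $\eta_0$. Continue the identity towards $\eta_0$ through the upper and lower half-planes, using (4.2) and Plemelj's formula. This gives
$$\tilde P-I=2\pi i\,\check T(\eta)\ \text{ just above }\eta_0,\qquad \tilde P-I=2\pi i\sum_{\omega<\eta_0}\mathcal D_\omega(\partial_\eta)\check T(\eta-\omega)\ \text{ just below }\eta_0.$$
Since $L$ is arbitrary, the branch $\check T^+$ from above continues across every positive ξ outside the semigroup. In terms of the branch $\check T^-$ from below,
$$\check T^+(\xi)=\sum_{\omega<\xi}\mathcal D_\omega(\partial_\xi)\,\check T^-(\xi-\omega). \tag{7.1}$$

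This relation is triangular. By induction on ξ, the branch $\check T^-$ also continues across the ray, and is a finite sum of the same form in $\check T^+$. Before the first horizontal period, (7.1) says that $\check T^+=\check T^-$. All of this holds in every direction. In particular $\check T$ is holomorphic off the half-lines $Z_e[1,\infty)$.

Now let $\xi(\ell)$ be a polygonal path with $\xi(\ell)\notin\mathcal P_\ell$. We claim that at each time the continuation is a finite sum of terms $\mathcal D\check T(\xi-\omega)$. Here $\mathcal D$ is a differential operator in $(\xi,\chi)$, $\check T$ is the principal branch or one of its boundary values, and ω is a sum of periods $Z_e$ of total length $\ell_\omega$ with
$$\ell_\omega+|\xi(\ell)-\omega|\le\ell. \tag{7.2}$$

This holds initially with ω = 0, and the inequality persists as ℓ increases. When $\xi-\omega$ crosses a cut, apply (7.1) or its inverse. The new terms have shifts $\omega+\omega'$, where ω′ is a sum of parallel periods lying on the segment $[0,\xi-\omega]$. So (7.2) still holds.

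A term can be singular only at a point $\xi=\omega+\omega'$ given by a nonempty sum of periods. By (7.2) such a point lies in $\mathcal P_\ell$, which the path avoids. On a path of bounded length only finitely many shifts and cuts occur, so the process has finitely many steps.

This proves the claim for polygonal paths. The set $\{(\ell,\omega):\omega\in\mathcal P_\ell\}$ is closed. Hence fine polygonal approximations of any allowed path give germs on discs of a fixed radius, and the general case follows.

The continuation is holomorphic in χ, so taking Fourier coefficients gives the result for $\hat Z$. For $\hat F=\log\hat Z$ we use the theorem of Kamimoto–Sauzin [KS]: resurgence with respect to a discrete filtered set closed under sums is preserved by substitution into convergent power series. The family $(\mathcal P_\ell)$ is such a set. Holomorphy of the Borel transform on a star-shaped domain is likewise preserved. ∎

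## 8. Proof of Theorem 3

Take θ = 0 and let Γ consist of the full rays. Then $T:=\mathcal S_0\hat T=T_\Gamma$. We work where $T\ne0$ and $\Theta\neq0$. The condition on Θ can be removed by continuity, since $TR$ is entire in χ by Fay's identity.

**The Fuchsian system.** Fix a generic base point $z_0$ and put
$$Y(z)=(z-z_0)\big[R(z^k,z_0^i)\big]_{i,k},\qquad \Psi=Y\operatorname{diag}\big(e^{x\int^{z^1}\lambda},\,e^{x\int^{z^2}\lambda}\big).$$
Across the Stokes graph, Ψ is multiplied on the right by the constant unipotent matrices given by (5.2). By Lemma 7(i), it extends holomorphically to a zero of φ from each adjacent sector. It is also holomorphic at $z_0$ and at ∞.

Near $z_k$ the weight is $O(|z-z_k|^{cx})$, with $c>0$ independent of χ. For large $x$, (5.1) therefore shows that $Y$ and $Y'$ have limits at $z_k$. So $\det Y$ continues holomorphically along every path in $\mathbb P^1$, and it is a nonzero constant.

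It follows that $\mathcal A=\Psi'\Psi^{-1}$ is a Fuchsian system with poles $z_k$ and exponents $\pm xr_k$. By construction, its monodromy is the nonabelianization of $\mathcal L_\chi$ twisted by $e^{x\int\lambda}$.

For $\chi=(0,\rho+\frac x{2\pi i}\oint_B\lambda)$, the holonomies are $e^{2\pi ix\nu}$ along $A$, $e^{-2\pi i\rho}$ along $B$, and $e^{\pm2\pi ixr_k}$ around the poles. They do not depend on the $z_k$. So the family is isomonodromic.

**The Hamiltonians.** Changing $z_0$ multiplies Ψ on the left by a constant, by Liouville's theorem. Hence $Y(z')^{-1}Y(z)=(z-z')[R(z^k,z'^i)]$, and the diagonal entries of $Y^{-1}dY$ are the values of $W$.

Label the sheets so that λ has residue $r_k$ at $z_k^1$, and put $\mathcal E_k\omega=r_k\big(\frac\omega{dz}(z_k^1)-\frac\omega{dz}(z_k^2)\big)$. Then
$$\tfrac12\operatorname*{Res}_{z_k}\operatorname{tr}\mathcal A^2=x^2h_k+x\,\mathcal E_kW.$$

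**The derivative of τ.** At fixed $z$ and ν we have $\partial_{z_k}\lambda=\mathcal E_k\omega_{0,2}$, since both sides have the same poles and vanishing $A$-periods. The variational formulas of [EO] give
$$\partial_{z_k}\omega_{g,n}=\mathcal E_k\omega_{g,n+1}\quad\big((g,n)\ne(0,0)\big),\qquad\partial_{z_k}F_0=h_k,\qquad \partial_\nu\omega_{g,n}=\oint_B\omega_{g,n+1}. \tag{8.1}$$
Here $\omega_{0,1}=\lambda$, and $F_0=\omega_{0,0}$ and $F_1=\omega_{1,0}$ are determined by these equations up to constants. Applying (8.1) term by term gives the formal identity
$$\Big(\partial_{z_k}+\partial_{z_k}F_1+\frac x{2\pi i}\Big(\partial_{z_k}\oint_B\lambda\Big)\cdot\partial_\beta\Big)\hat T(0,\beta)=x\,\mathcal E_k\sum_{\mathbf n}c_{\mathbf n}\hat Z(\mathbf n)\hat W_{\mathbf n}. \tag{8.2}$$

By Proposition 5, the right side is built from the bordered series at $p=z_k^1$ and $p=z_k^2$. Its extra entries are $O(e^{c|w|})$ along the rays, with $c$ independent of χ. The argument of §4 therefore shows that it is Borel summable for small ħ, with sum $x\,T\,\mathcal E_kW$.

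All estimates are locally uniform in φ, so $\partial_{z_k}$ commutes with summation. Summing (8.2) gives
$$\partial_{z_k}\log\tau=x^2h_k+x\,\mathcal E_kW=\tfrac12\operatorname*{Res}_{z_k}\operatorname{tr}\mathcal A^2 .$$
This is the defining equation of the Jimbo–Miwa–Ueno tau function. ∎
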